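\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oish}{\widetilde{O}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}

\title{Approximate Distance Preservers in Faulty Directed Graphs:\\ Near-Linear Size for Any Fixed Number of Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study sparse subgraphs of a weighted directed graph that keep all distances from a source node within a factor of $1+\eps$, no matter which $f$ edges or nodes fail.
Baswana, Choudhary, Hussain, and Roditty (SODA '18) constructed such subgraphs of near-linear size for one failure.
For two or more failures, to our knowledge, no subquadratic bound was known for any constant stretch.

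Our main result is that near-linear size is possible for every fixed number of failures: an $n$-node directed graph with edge lengths in $[1,W]$ always has such a subgraph on
$n \log(nW) \cdot (f \log n/\eps)^{O(f)}$
edges.
For fixed $f$ and $\eps$, this is optimal up to factors polylogarithmic in $n$, and the subgraph can be found in randomized polynomial time.
We also obtain subquadratic bounds for arbitrary sets of $n^{2-\Omega(1)}$ demand pairs.

The proof builds on the method that Abboud and Bodwin introduced for reachability preservers, which counts collisions between required edges.
We give a version of this method that tolerates both failures and approximation.
\end{abstract}

\section{Introduction}

This paper is about the cost of protecting short routes in a directed network against several simultaneous failures.
For a concrete case, take an $n$-node directed graph $G$ with polynomially bounded edge lengths and a source node $s$.
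We would like to discard most of the edges, subject to one guarantee: whichever three edges or nodes later fail, our subgraph still has a path from $s$ to each node that is at most one percent longer than the best path left in $G$.
How sparse can the subgraph be?
If any path at all were acceptable, then $O(n)$ edges would be enough \cite{BCR16}.
If we insisted on exact shortest paths, then we could be forced to keep $\Omega(n^2)$ edges \cite{DTCR08}, and $\Omega(n^{7/4})$ edges even with unit lengths \cite{Parter15}.
Does one percent of slack behave like the first requirement, or like the second?

Shortest path trees are among the most widely used graph structures, and one failed edge can destroy them.
Their fault-tolerant counterparts have accordingly received much attention.
Still, the question above has remained open for directed graphs as soon as there is more than one failure.

We use the following terminology.
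Graphs are simple and directed, with $n\ge2$ nodes and real edge lengths in $[1,W]$, and logarithms are base $2$.
An \emph{element} of a graph is a node or an edge.
A walk \emph{avoids} a set $F$ of elements if it contains none of them, and $\dist_{G\setminus F}(s,t)$ is the least length of an $s\leadsto t$ walk in $G$ that avoids $F$.

\begin{definition}[Fault-Tolerant Approximate Preservers]
Let $G=(V,E)$ be a graph and let $P\subseteq V\times V$ be a set of demand pairs.
A subgraph $H$ is an \emph{$(f,\eps)$-preserver} of $G,P$ if
$$\dist_{H\setminus F}(s,t)\le(1+\eps)\dist_{G\setminus F}(s,t)$$
for every $(s,t)\in P$ and every set $F$ of at most $f$ elements.
\end{definition}

Throughout, $f\ge1$ is an integer and $0<\eps\le1$.

\subsection{Preserver Upper Bounds}

Our main result is that approximate distances are almost as cheap to protect as reachability.

\begin{theorem}[Sparse Single-Source Preservers]\label{thm:main}
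There is an absolute constant $c$ such that, for every $n$-node directed graph $G=(V,E)$ and source $s\in V$, there is an $(f,\eps)$-preserver $H$ of $G,\{s\}\times V$ with
$$|E(H)|=O\left(n\log(nW)\log^2 n\cdot\left(\frac{cf\log^3 n}{\eps^2}\right)^{f}\right).$$
\end{theorem}

In the opening example, this gives $\Oish(n)$ edges.
For constant $\eps$ and polynomial $W$, the size remains $n^{1+o(1)}$ for all $f=o(\log n/\log\log n)$.

The closest prior result is due to Baswana, Choudhary, Hussain, and Roditty \cite{BCHR18}.
They proved a bound of $\Oish(\eps^{-1}n\log W)$ for a single failure, and showed that it is tight up to logarithmic factors.
For $f\ge2$ we know of no earlier subquadratic bound in weighted directed graphs, for any constant stretch.
In unweighted directed graphs, the best bounds we know of are those for exact distances, which must exceed linear size by a polynomial factor.
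See Table~\ref{tab:prior}.

\begin{table}[t]
\begin{center}\small
\begin{tabular}{lllll}
\toprule
\textbf{Stretch} & \textbf{Failures} & \textbf{Size} & \textbf{Notes} & \textbf{Citation}\\
\midrule
Reachability & $f$ & $O(2^fn)$ & & \cite{BCR16}\\
Exact & $1$ & $\Theta(n^{3/2})$ & Unweighted only & \cite{PP13}\\
Exact & $2$ & $\Theta(n^{5/3})$ & Unweighted only & \cite{Parter15,GK17}\\
Exact & $f$ & $\Oish(fn^{2-1/2^f})$ & Unweighted only & \cite{BGPV17}\\
$2f+1$ & $f$ edges & $O(fn)$ & Undirected only & \cite{BGLP16}\\
$1+\eps$ & $1$ & $O(\eps^{-2}n\log n)$ & Undirected only & \cite{BGLP14}\\
$1+\eps$ & $1$ & $\Oish(\eps^{-1}n\log W)$ & & \cite{BCHR18}\\
$1+\eps$ & $f$ & $n\log(nW)(f\log n/\eps)^{O(f)}$ & & \textbf{this paper}\\
\bottomrule
\end{tabular}
\caption{\label{tab:prior} Sizes of fault-tolerant subgraphs for the demand pairs $\{s\}\times V$.}
\end{center}
\end{table}

Theorem~\ref{thm:main} also applies to undirected graphs: replace each edge by two opposite edges, and replace $f$ by $2f$.
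For demand pairs $S\times V$, one can take a union over the sources.
The resulting factor of $|S|$ is necessary, as a directed biclique shows.
When the demand pairs have no particular structure, we get:

\begin{theorem}\label{thm:pairs}
For every $n$-node directed graph $G$ and nonempty set of demand pairs $P$, there is an $(f,\eps)$-preserver $H$ of $G,P$ with
$$|E(H)|\le n^{2-\frac{2}{f+2}}\,|P|^{\frac1{f+2}}\cdot\log(nW)\cdot\left(\frac{2f\log n}{\eps}\right)^{O(f)}.$$
\end{theorem}

For fixed $f,\eps$ and polynomial $W$, this is subquadratic whenever $|P|\le n^{2-\Omega(1)}$.
By contrast, preserving exact weighted distances can require $\Omega(n^2)$ edges for one pair and two failures \cite{BGPV17}.
Both theorems are constructive when $f$ is fixed:

\begin{theorem}[Construction of Preservers]\label{thm:alg}
There is a randomized algorithm that always outputs a preserver as in Theorem~\ref{thm:main} or Theorem~\ref{thm:pairs}, and uses $n^{O(f)}\log(nW)$ arithmetic operations in expectation.
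\end{theorem}

Our starting point is the work of Abboud and Bodwin on reachability preservers \cite{AB18}.
They observe that every edge of a minimal preserver is \emph{required} by some demand, and say that two demands \emph{collide} when they require different edges into the same node.
They then bound the collisions by splicing: if there are too many among demands with a common source, then pieces of their paths can be joined into a route that skips a required edge.

Two things go wrong with this plan in our setting.
First, an edge of a minimal approximate preserver can be required by a negligible margin, because the permitted error has been spent elsewhere on the path.
Skipping such edges one at a time lets the error build up over as many as $n$ splices.
We therefore replace required edges by \emph{rigid} edges.
Roughly, an edge of a path is rigid if every bypass that ends at its head is longer, by a factor of $1+\delta$, than the subpath it replaces.
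Errors of this kind can be charged to disjoint subpaths, so they stay small in total.
A sampling argument then takes over the role of minimality.

Second, each demand has its own failures, and these may block the spliced route.
We show that a large collision offers many disjoint spliced routes.
Blocking them ties up one failure of each demand, in a place that few of the other paths visit.
This lets us induct on $f$.

\subsection{Preserver Lower Bounds}

The reachability bound of \cite{BCR16} has no dependence on the edge lengths, and for $f=1$ there is of course no exponential term.
It is natural to ask whether the factors $\log W$ and $2^{\Omega(f)}$ must appear together.
They must:

\begin{theorem}\label{thm:lb}
If $2^{f+1}\le n$ and $W\ge(n/\eps)^2$, then there is an $n$-node directed acyclic graph with a source $s$ for which every $(f,\eps)$-preserver $H$ of $\{s\}\times V$ has
$$|E(H)|=\Omega\left(n\cdot\min\left\{n,\ \frac{2^f\log W}{\eps}\right\}\right).$$
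\end{theorem}

The construction is a simple combination of the ideas behind the $\Omega(2^fn)$ lower bound of \cite{BCR16} and the $\Omega(\eps^{-1}n\log W)$ lower bound of \cite{BCHR18}.
It shows that, for fixed $f$ and $\eps$, Theorem~\ref{thm:main} is optimal up to factors polylogarithmic in $n$.
We do not determine the right dependence on $\eps$ or on $\log n$.
Their exponents grow with $f$ in our upper bound and not in our lower bound, and for $f=1$ the bound of \cite{BCHR18} has a better dependence on $\eps$ than ours.

\subsection{Related Work}

\emph{Fault-tolerant BFS structures} are the exact, unweighted version of our problem.
They were introduced by Parter and Peleg \cite{PP13}, and Parter \cite{Parter15} showed that they can require $\Omega(n^{2-1/(f+1)})$ edges for fixed $f$.
The upper bound of Bodwin, Grandoni, Parter, and Vassilevska Williams \cite{BGPV17} examines the last edges of paths into one target and removes one failure per level of recursion.
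Our Lemma~\ref{lem:collision} follows this outline, with a different method for removing the failure.
Approximate versions in undirected graphs appear in \cite{PP14,BGLP14,BGLP16}.

\emph{Fault-tolerant reachability preservers} for general demand pairs were studied in \cite{CC20,CCC22}.
Our derivation of Theorem~\ref{thm:pairs} from Theorem~\ref{thm:main} is the usual division into long and short paths, as used for reachability in \cite{AB18,CCC22}.
The short paths are handled by the branching trees used by Chechik, Cohen, Fiat, and Kaplan \cite{CCFK17} in their approximate distance oracles for undirected graphs.
More recently, Dey and Kavitha \cite{DK26} considered fault-tolerant subgraphs for low-cost arborescences, and Bals et al.\ \cite{BDHNR26} gave fast constructions of sourcewise approximate preservers without failures.

Several other ingredients of our proof are borrowed.
Adding whole paths to a growing subgraph is the \emph{path buying} method of \cite{BKMP10}.
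Tracking the number of edges that a path is still missing is central to the work of Kogan and Parter \cite{KP22}.
The symmetry argument in Lemma~\ref{lem:sample} comes from randomized linear programming \cite{Clarkson95,GW01}, and Claim~\ref{clm:cover} is the covering step in the classical one-sided maximal inequality.

\section{Preserver Upper Bounds}

We prove the two extremal bounds first, and then explain how to compute the preservers.
We write $|\pi|$ for the length of a walk $\pi$.
For a simple path $\pi$, we write $\pi[x\leadsto y]$ for its subpath from $x$ to $y$.

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\eps\ge1/n$, since otherwise $G$ itself meets the bound.
The proof has four steps.
We bound the size of a collision at one node, and deduce that in any large family of paths, some path can be cheaply rerouted through the others.
We then show that buying a random sample of paths helps half of all demands, and we iterate.

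\paragraph{Step 1: Collisions Are Small.}
In this step, edge lengths may be any positive reals.

\begin{definition}[Collision]\label{def:collision}
Let $z\ne s$ be a node, let $g\ge0$ be an integer, and let $0<\delta\le1$.
A \emph{$(g,\delta)$-collision at $z$} is a family $(\pi_i,F_i)_{i\in I}$, where $F_i$ is a set of at most $g$ elements and $\pi_i$ is a simple $s\leadsto z$ path avoiding $F_i$, with the following property.
Write $\ell_i(x):=|\pi_i[x\leadsto z]|$.
\begin{itemize}
\item[$(*)$] For every $i\in I$ and every node $x\ne z$ of $\pi_i$, each $x\leadsto z$ walk that uses only edges of the paths $\pi_k$ with $k\ne i$, and that has length at most $(1+\delta)\ell_i(x)$, contains an element of $F_i$.
\end{itemize}
\end{definition}

Any subfamily of a collision is a collision.
Also, the paths of a collision have distinct last edges: if $\pi_i$ and $\pi_k$ both ended with $(x,z)$, then this one-edge walk would violate $(*)$.

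\begin{lemma}\label{lem:collision}
Let $a>0$ and $\rho\ge2$.
Suppose that every edge has length at least $a$.
Then an $(f,\delta)$-collision whose paths have length at most $\rho a$ has at most
$$K:=\left(\frac{c_0f\log\rho}{\delta^2}\right)^f$$
members, where $c_0\ge1$ is an absolute constant.
\end{lemma}

We will twice use a standard fact: a directed graph on $N$ nodes with all out-degrees at most $d$ has an independent set of size at least $N/(2d+1)$.
Indeed, each of its subgraphs has a node with at most $2d$ neighbors, so it can be greedily colored with $2d+1$ colors.

\begin{proof}[Proof of Lemma \ref{lem:collision}]
A $(0,\delta)$-collision has at most one member.
Otherwise, take two members $i,k$ with $|\pi_k|\le|\pi_i|$; the walk $\pi_k$ violates $(*)$ for $i$ at $x=s$.

Now let $1\le g\le f$, and consider a $(g,\delta)$-collision indexed by $I$.
We will extract from it a $(g-1,\delta)$-collision with at least $(|I|-1)/q$ members, where
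$$q:=3\cdot\left(1+\log_{1+\delta/3}\rho\right)\cdot\left\lceil\frac6\delta\right\rceil\cdot(2f+3)=O\left(\frac{f\log\rho}{\delta^2}\right).$$
By induction this gives $|I|\le(q+1)^g$, which proves the lemma.

\medskip\noindent\emph{Territories.}
We grow all of the paths backwards from $z$ at the same speed.
Formally, go through the pairs $(i,x)$, where $x\ne z$ is a node of $\pi_i$, in increasing order of $\ell_i(x)$, breaking ties arbitrarily.
Skip the pair if $i$ has already stopped.
Otherwise, if $x$ is unclaimed, then $i$ \emph{claims} $x$.
If $x$ has been claimed, then $i$ \emph{stops}; we set $x_i:=x$, and we call the member that claimed $x$ the \emph{parent} $p(i)$ of $i$.
Note that $p(i)\ne i$, and that
\begin{equation}\label{eq:parent}
\ell_{p(i)}(x_i)\le\ell_i(x_i).
\end{equation}
A member that never stops must claim $s$, so there is at most one such member.

If $i$ stops, its \emph{territory} $T_i$ is the set of nodes and edges of $\pi_i$ strictly between $x_i$ and $z$.
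If $i$ never stops, $T_i$ consists of all elements of $\pi_i$ except $z$.
The nodes in $T_i$ are exactly those claimed by $i$.
Each edge in $T_i$ either enters a node claimed by $i$ or is the last edge of $\pi_i$.
Hence the territories are pairwise disjoint.

\medskip\noindent\emph{A uniform subfamily.}
Starting from the members that stop, we pass to a subfamily three times.
\begin{enumerate}
\item We keep at least a third of them, so that no kept member is the parent of a kept member.
This uses the fact above with $d=1$.
\item The values $\ell_i(x_i)$ lie in $[a,\rho a]$.
Losing a factor of at most $1+\log_{1+\delta/3}\rho$, we keep members for which $r\le\ell_i(x_i)<(1+\delta/3)r$, for a common value $r$.
\item By \eqref{eq:parent}, the values $\ell_{p(i)}(x_i)$ now lie in $[0,2r)$.
Losing a factor of at most $\lceil6/\delta\rceil$, we keep members for which these values lie in a common interval of width $\delta r/3$.
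\end{enumerate}
Let $J$ be the set of members that remain.

\medskip\noindent\emph{Spliced routes.}
For each $p$, list the members $i\in J$ with parent $p$ in the order in which the nodes $x_i$ appear along $\pi_p$, breaking ties arbitrarily.
Let $i^+$ be the member that follows $i$ in its list, if there is one.
With $p=p(i)$, define an $x_i\leadsto z$ path
$$Q_i:=\begin{cases}
\pi_p[x_i\leadsto x_{i^+}]\circ\pi_{i^+}[x_{i^+}\leadsto z]&\text{if $i^+$ exists,}\\
\pi_p[x_i\leadsto z]&\text{otherwise.}
\end{cases}$$
In the first case $|Q_i|\le\delta r/3+(1+\delta/3)r$, and in the second case $|Q_i|\le\ell_i(x_i)$ by \eqref{eq:parent}.
So in both cases
\begin{equation}\label{eq:short}
|Q_i|\le(1+\delta)r.
\end{equation}

Let $X_i$ be the set of elements of $Q_i$ other than $x_i$ and $z$.
It consists of a segment of $T_p$, together with $T_{i^+}$ if $i^+$ exists.
The segments belonging to one list are disjoint, since each begins just after the previous one ends.
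Each member of $J$ follows at most one other member, and no member of $J$ is the parent of a member of $J$.
Since the territories are disjoint, it follows that the sets $X_i$, $i\in J$, are pairwise disjoint.

\begin{claim}\label{clm:block}
Let $i,k\in J$, where $k$ is not $i^+$ (but possibly $k=i$).
If $\pi_k$ contains a node $y\ne z$ of $Q_i$, then $F_k\cap X_i\ne\emptyset$.
\end{claim}
\begin{proof}
Since $p(i)\notin J$, the member $k$ is neither $p(i)$ nor $i^+$.
The node $y$ lies in the territory of one of these two, so $y\notin T_k$.
Thus $y$ appears on $\pi_k$ no later than $x_k$, and $\ell_k(y)\ge\ell_k(x_k)\ge r$.
The walk $Q_i[y\leadsto z]$ uses only edges of paths other than $\pi_k$, and by \eqref{eq:short} it has length at most $(1+\delta)\ell_k(y)$.
By $(*)$ it contains an element of $F_k$.
This element is not $y$ or $z$, since these lie on $\pi_k$, so it belongs to $X_i$.
\end{proof}

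\noindent\emph{Removing a failure.}
Applying Claim~\ref{clm:block} with $k=i$ and $y=x_i$, we can choose an element $\phi_i\in F_i\cap X_i$ for each $i\in J$.

Next, fix $k\in J$.
If $\pi_k$ meets $X_i$, then it contains a node $y\ne z$ of $Q_i$; when the shared element is an edge, take $y$ to be its tail.
So either $k=i^+$, which holds for at most one $i$, or $F_k$ meets $X_i$, which holds for at most $g$ values of $i$ by disjointness.
Therefore $\pi_k$ meets at most $g+1$ of the sets $X_i$.
Draw an arc from $k$ to $i\ne k$ whenever $\pi_k$ meets $X_i$, and take an independent set $J'\subseteq J$ with $|J'|\ge|J|/(2g+3)$.

For $i\in J'$, the element $\phi_i$ is not on $\pi_i$, because $\phi_i\in F_i$.
It is not on $\pi_k$ for any other $k\in J'$, by independence.
So it is not on any walk made from edges of these paths, and property $(*)$ for the family $J'$ remains true when $\phi_i$ is removed from $F_i$.
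Hence $(\pi_i,F_i\setminus\{\phi_i\})_{i\in J'}$ is a $(g-1,\delta)$-collision, and $|J'|\ge(|I|-1)/q$.
\end{proof}

\paragraph{Step 2: Large Families Can Be Rerouted.}
We treat one distance scale $D$ at a time.
Set
$$b:=\lceil\log n\rceil,\qquad\Delta:=\frac{\eps D}{2(b+2)},\qquad\delta:=\frac{\Delta}{8D}=\frac{\eps}{16(b+2)}.$$
While working at this scale, we add $\Delta/n$ to the length of every edge.
The notation $|\cdot|$ refers to these adjusted lengths, while $\dist$ still refers to the original ones.
The adjustment adds at most $\Delta$ to the length of any simple path.
All paths in our families will have length at most $2D$, so Lemma~\ref{lem:collision} applies with $a=\Delta/n$ and $\rho=4n(b+2)/\eps$.
Since $\eps\ge1/n$, its bound is
\begin{equation}\label{eq:K}
K=\left(O\left(\frac{f\log^3n}{\eps^2}\right)\right)^f.
\end{equation}

Let $H$ be a set of edges, which we think of as already bought, and let $1\le m\le2n$ be an integer.

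\begin{definition}[Requests and Relief]
An \emph{$(H,m)$-request} is a triple $(t,F,\pi)$, where $F$ is a set of at most $f$ elements, and $\pi$ is a simple $s\leadsto t$ path that avoids $F$, has $|\pi|\le2D$, and has at most $m$ edges outside $H$.
An edge set $H'$ \emph{relieves} this request if there is an $s\leadsto t$ path in $G$ that avoids $F$, has length at most $|\pi|+\Delta$, and has at most $m/2$ edges outside $H'$.
\end{definition}

Relief is preserved when edges are added to $H'$.
It is also enough to exhibit a walk with the stated properties, since its cycles can be removed.

\begin{lemma}\label{lem:stuck}
Let $(t_i,F_i,\pi_i)$, $1\le i\le N$, be $(H,m)$-requests.
Suppose that for every $i$, the $i^{th}$ request is not relieved by $H\cup\bigcup_{k\ne i}E(\pi_k)$.
Then $N\le4nK/m$.
\end{lemma}

The proof uses the following covering claim.

\begin{claim}\label{clm:cover}
Let $M$ be a set of edges of a simple path $\pi$, and for each $e\in M$ let $\sigma_e$ be a subpath of $\pi$ whose last edge is $e$.
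Then some of the subpaths $\sigma_e$ are pairwise edge-disjoint and together contain all of $M$.
\end{claim}
\begin{proof}
Repeatedly take the last edge $e\in M$ that is not yet covered, and select $\sigma_e$.
Each such edge comes before all previously selected subpaths, so the selected subpaths are edge-disjoint.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stuck}]
Fix $i$.
Call an edge of $\pi_i$ \emph{private} if it is not in $H$ and not on any $\pi_k$ with $k\ne i$.
There are at most $m$ private edges.
Let $\mu(x,z)$ be the number of private edges on $\pi_i[x\leadsto z]$, and let $\eta:=\Delta/m$.
We classify a private edge with head $z$ as follows.
\begin{itemize}
\item It is \emph{avoidable} if, for some node $x$ before $z$ on $\pi_i$, there is an $x\leadsto z$ walk that avoids $F_i$, uses only edges of the paths $\pi_k$ with $k\ne i$, and has length at most $|\pi_i[x\leadsto z]|+\eta\mu(x,z)$.
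\item It is \emph{thin} if, for some node $x$ before $z$ on $\pi_i$, we have $\eta\mu(x,z)<\delta\,|\pi_i[x\leadsto z]|$.
\item It is \emph{rigid} if it is neither avoidable nor thin.
\end{itemize}

By Claim~\ref{clm:cover}, we can cover the avoidable edges by edge-disjoint subpaths $\pi_i[x\leadsto z]$, each of which has a replacement walk as in the definition.
Make all of these replacements at once.
The result is an $s\leadsto t_i$ walk that avoids $F_i$ and has length at most $|\pi_i|+\eta m=|\pi_i|+\Delta$.
Its only edges outside $H\cup\bigcup_{k\ne i}E(\pi_k)$ are private edges that are not avoidable.
Since the request is not relieved, there are more than $m/2$ such edges.

Similarly, we can cover the thin edges by edge-disjoint subpaths that each satisfy $\mu(x,z)<(\delta/\eta)|\pi_i[x\leadsto z]|$.
Summing over these subpaths, the number of thin edges is at most
$$\frac\delta\eta\cdot|\pi_i|\le\frac{\Delta}{8D}\cdot\frac m\Delta\cdot2D=\frac m4.$$
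We conclude that each path $\pi_i$ has more than $m/4$ rigid edges.

We now count rigid edges by their heads.
Fix a node $z$, and let $I_z$ be the set of indices $i$ for which $\pi_i$ has a rigid edge entering $z$.
Take $i\in I_z$ and any node $x$ before $z$ on $\pi_i$.
Because the edge is neither avoidable nor thin, every $x\leadsto z$ walk that avoids $F_i$ and uses only edges of the other paths has length greater than
$$|\pi_i[x\leadsto z]|+\eta\mu(x,z)\ge(1+\delta)\,|\pi_i[x\leadsto z]|.$$
So $(\pi_i[s\leadsto z],F_i)_{i\in I_z}$ is an $(f,\delta)$-collision at $z$, and Lemma~\ref{lem:collision} gives $|I_z|\le K$.
A simple path enters $z$ at most once, so $Nm/4\le\sum_z|I_z|\le nK$.
\end{proof}

\paragraph{Step 3: Buying a Random Sample.}
Lemma~\ref{lem:stuck} limits the size of a family in which no request is helped by the others.
By symmetry, this forces a random sample to help most requests outside the sample as well.

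\begin{lemma}\label{lem:sample}
Let $R$ be a nonempty finite set of $(H,m)$-requests.
Draw $N:=\lceil8nK/m\rceil$ requests from $R$ independently and uniformly, and let $H'$ be the union of $H$ with the edges of their paths.
Then $|H'\setminus H|\le10nK$, and the expected fraction of $R$ that is relieved by $H'$ is at least $1/2$.
\end{lemma}
\begin{proof}
We have $|H'\setminus H|\le Nm\le8nK+m\le10nK$.

For the second statement, make one additional independent draw.
Call one of the $N+1$ draws \emph{stuck} if its request is not relieved by $H$ together with the paths of the other $N$ draws.
A stuck request is, in particular, not relieved by $H$ together with the paths of the other stuck draws.
So the stuck draws satisfy the hypothesis of Lemma~\ref{lem:stuck}, and there are at most $4nK/m\le(N+1)/2$ of them.
All draws are equally likely to be stuck, so the additional draw is stuck with probability at most $1/2$.
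This probability is exactly the expected fraction of $R$ that is not relieved by $H'$.
\end{proof}

\paragraph{Step 4: Building the Preserver.}
A \emph{demand at scale $D$} is a pair $(t,F)$, where $F$ is a set of at most $f$ elements and
$$D/2<\dist_{G\setminus F}(s,t)\le D.$$
Since $G$ has at most $n^2$ elements, there are at most $n(n^2+1)^f\le n^{3f+1}$ demands.

We maintain an edge set $H$, initially empty, and a simple $s\leadsto t$ path $\pi_{t,F}$ avoiding $F$ for each demand.
Initially $\pi_{t,F}$ is a shortest such path under the original lengths.
We run $b+1$ phases, with $m=2^b,2^{b-1},\dots,1$.
At the start of the $j^{th}$ phase, each path will satisfy
\begin{equation}\label{eq:invariant}
|\pi_{t,F}|\le\dist_{G\setminus F}(s,t)+j\Delta\qquad\text{and}\qquad|E(\pi_{t,F})\setminus H|\le m.
\end{equation}
This holds for $j=1$.
As $j\Delta\le\eps D/2\le D$, it implies that each $(t,F,\pi_{t,F})$ is an $(H,m)$-request, and these remain $(H,m)$-requests as $H$ grows.

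The paths stay fixed during a phase, which consists of \emph{rounds}.
In each round, let $R$ be the set of requests that are not yet relieved by $H$.
By Lemma~\ref{lem:sample}, there is a way to add at most $10nK$ edges to $H$ that relieves at least half of $R$, and we add these edges.
After $O(f\log n)$ rounds, all requests are relieved.
We end the phase by replacing each $\pi_{t,F}$ with a simple path that witnesses its relief.
This establishes \eqref{eq:invariant} with $j+1$ and $m/2$ in place of $j$ and $m$.

After the last phase, each path has at most $1/2$ of an edge outside $H$, so it lies in $H$.
Original lengths are no larger than adjusted lengths, so
$$\dist_{H\setminus F}(s,t)\le\dist_{G\setminus F}(s,t)+(b+2)\Delta=\dist_{G\setminus F}(s,t)+\frac{\eps D}2\le(1+\eps)\dist_{G\setminus F}(s,t)$$
for every demand at scale $D$.
Over all phases and rounds, we have bought $O(nKf\log^2n)$ edges.

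Every finite nonzero distance lies in $[1,nW]$.
So the union of these edge sets over the scales $D=1,2,4,\dots,2^{\lceil\log(nW)\rceil}$ is an $(f,\eps)$-preserver of $G,\{s\}\times V$.
It has
$$O\left(nKf\log^2n\cdot\log(nW)\right)$$
edges.
Substituting \eqref{eq:K}, and absorbing the factor $f\le2^f$ into $c^f$, proves Theorem~\ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:pairs}}

Let $L$ be a positive integer to be chosen below.
For each $(s,t)\in P$ and each set $F$ of at most $f$ elements with $\dist_{G\setminus F}(s,t)<\infty$, fix a shortest $s\leadsto t$ path avoiding $F$.
Call this path \emph{long} if it has more than $L$ edges, and \emph{short} otherwise.

\begin{itemize}
\item There are at most $n^{3f+2}$ long paths, and each has more than $L$ nodes.
The greedy algorithm therefore finds a set $S$ of $O(fn\log n/L)$ nodes that meets all of them.
For each $v\in S$, we include an $(f,\eps)$-preserver of $\{v\}\times V$ and one of $V\times\{v\}$.
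Both come from Theorem~\ref{thm:main}, the second after reversing all edges.
If the long path for $(s,t)$ and $F$ contains $v\in S$, then
$$\dist_{H\setminus F}(s,t)\le(1+\eps)\left(\dist_{G\setminus F}(s,v)+\dist_{G\setminus F}(v,t)\right)=(1+\eps)\dist_{G\setminus F}(s,t).$$

\item For the short paths, fix $(s,t)\in P$.
Given a set $X$ of elements, let $\pi_X$ be a shortest path among the $s\leadsto t$ paths that avoid $X$ and have at most $L$ edges, if any exist.
Build a tree of sets with root $\emptyset$.
When $|X|<f$ and $\pi_X$ exists, the children of $X$ are the sets $X\cup\{\phi\}$, for the at most $2L+1$ elements $\phi$ of $\pi_X$.
We include every path $\pi_X$ in the tree, which costs $O(3^fL^{f+1})$ edges.

Suppose that the path fixed for $(s,t)$ and $F$ is short.
For every $X\subseteq F$, the path $\pi_X$ exists and has length at most $\dist_{G\setminus F}(s,t)$.
Start at the root, and as long as $\pi_X$ contains some $\phi\in F$, move to the child $X\cup\{\phi\}\subseteq F$.
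After at most $f$ moves we reach a path that avoids $F$, so this distance is preserved exactly.
\end{itemize}

The total number of edges is at most
$$O\left(3^f|P|L^{f+1}\right)+\frac{n^2}L\cdot\log(nW)\cdot\left(\frac{2f\log n}\eps\right)^{O(f)}.$$
Choosing $L:=\lceil(n^2/|P|)^{1/(f+2)}\rceil$ gives the claimed bound.

\subsection{Constructing the Preservers}

We now prove Theorem~\ref{thm:alg}, starting with the single-source case.
If $\eps<1/n$ or $K\ge n$, we output $G$, which meets the size bound.
Otherwise, we follow Step 4 at each scale.
The demands and their initial paths can be listed using $n^{O(f)}$ shortest path computations.
Two further operations are needed.

\paragraph{Testing Relief.}
To decide whether $H'$ relieves a request $(t,F,\pi)$, make copies of $G\setminus F$ numbered $0,\dots,\lfloor m/2\rfloor$.
Edges of $H'$ stay within a copy, and all other edges lead to the next copy.
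A shortest path computation from the first copy of $s$ decides the question and supplies a witness.

\paragraph{Finding a Good Sample.}
In Lemma~\ref{lem:sample}, the relieved fraction is at most $1$ and has expectation at least $1/2$.
It is therefore at least $1/4$ with probability at least $1/3$.
In each round we resample until this happens, discarding the unsuccessful samples.
This takes at most three attempts in expectation.
Relieving a quarter of $R$ instead of half changes the number of rounds by only a constant factor.

\medskip
The output is always correct and always meets the size bound, and each scale takes $n^{O(f)}$ operations in expectation.
For Theorem~\ref{thm:pairs}, we run this algorithm at most $2n$ times, and we find the paths $\pi_X$ using $L$ rounds of the Bellman--Ford algorithm.

\section{Preserver Lower Bounds}

In this section we prove Theorem~\ref{thm:lb}.
The idea is that $f-1$ failures can isolate one leaf of a binary tree, and the last failure can then select a length scale.

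\paragraph{The Construction.}
Let
$$h:=\min\left\{\left\lfloor\frac n{2^{f+1}}\right\rfloor,\ 1+\left\lfloor\log_{1+4\eps}\sqrt W\right\rfloor\right\}\ge1.$$
Take a complete binary tree of depth $f-1$, directed away from its root $s$.
Extend each of its $2^{f-1}$ leaves to a directed path $v_1,\dots,v_h$, where $v_1$ is the leaf itself.
All of these edges have length $1$.
So far we have used at most $2^{f-1}(h+1)\le n/2$ nodes, and we call the remaining nodes \emph{targets}.

From the $j^{th}$ node $v_j$ of each path, add an edge to every target, with length
$$w_j:=\frac n\eps\,(1+4\eps)^{h-j}.$$
These lengths lie in $[1,W]$, because both $n/\eps$ and $(1+4\eps)^{h-1}$ are at most $\sqrt W$.

\paragraph{Every Edge into a Target Is Needed.}
Fix an edge $(v_j,t)$ into a target.
Let $F$ consist of the $f-1$ tree edges that branch off the path from $s$ to the corresponding leaf $v_1$, together with the edge $(v_j,v_{j+1})$ if $j<h$.
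In $G\setminus F$, the only in-neighbors of $t$ that are reachable from $s$ are $v_1,\dots,v_j$ on this one path.
Using the edge $(v_j,t)$, we get
$$\dist_{G\setminus F}(s,t)\le n+w_j\le(1+\eps)w_j.$$
Any other $s\leadsto t$ path in $G\setminus F$ ends with an edge of length at least $(1+4\eps)w_j>(1+\eps)^2w_j$.
So every $(f,\eps)$-preserver contains $(v_j,t)$.

There are at least $2^{f-1}h\cdot n/2$ edges into targets.
Since $\ln(1+4\eps)\le4\eps$, we have
$$h\ge\min\left\{\frac n{2^{f+2}},\ \frac{\ln W}{8\eps}\right\},$$
and Theorem~\ref{thm:lb} follows.

\begin{thebibliography}{99}

\bibitem{AB18}
A.~Abboud and G.~Bodwin.
Reachability preservers: New extremal bounds and approximation algorithms.
In \emph{SODA}, 2018.

\bibitem{BDHNR26}
B.~Bals, D.~Dadush, G.~Hoppenworth, Y.~Nazari, and R.~Rao K.N.
Faster directed hopsets, distance preservers, and deterministic shortcut sets.
arXiv:2610.12057, 2026.

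\bibitem{BCHR18}
S.~Baswana, K.~Choudhary, M.~Hussain, and L.~Roditty.
Approximate single source fault tolerant shortest path.
In \emph{SODA}, 2018. Journal version in \emph{ACM Transactions on Algorithms}, 2020.

\bibitem{BCR16}
S.~Baswana, K.~Choudhary, and L.~Roditty.
Fault tolerant subgraph for single source reachability: Generic and optimal.
In \emph{STOC}, 2016.

\bibitem{BKMP10}
S.~Baswana, T.~Kavitha, K.~Mehlhorn, and S.~Pettie.
Additive spanners and $(\alpha,\beta)$-spanners.
\emph{ACM Transactions on Algorithms}, 2010.

\bibitem{BGLP14}
D.~Bil\`o, L.~Gual\`a, S.~Leucci, and G.~Proietti.
Fault-tolerant approximate shortest-path trees.
In \emph{ESA}, 2014.

\bibitem{BGLP16}
D.~Bil\`o, L.~Gual\`a, S.~Leucci, and G.~Proietti.
Multiple-edge-fault-tolerant approximate shortest-path trees.
In \emph{STACS}, 2016.

\bibitem{BGPV17}
G.~Bodwin, F.~Grandoni, M.~Parter, and V.~Vassilevska Williams.
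Preserving distances in very faulty graphs.
In \emph{ICALP}, 2017.

\bibitem{CCC22}
D.~Chakraborty, K.~Chatterjee, and K.~Choudhary.
Pairwise reachability oracles and preservers under failures.
In \emph{ICALP}, 2022.

\bibitem{CC20}
D.~Chakraborty and K.~Choudhary.
New extremal bounds for reachability and strong-connectivity preservers under failures.
In \emph{ICALP}, 2020.

\bibitem{CCFK17}
S.~Chechik, S.~Cohen, A.~Fiat, and H.~Kaplan.
$(1+\eps)$-approximate $f$-sensitive distance oracles.
In \emph{SODA}, 2017.

\bibitem{Clarkson95}
K.~L. Clarkson.
Las Vegas algorithms for linear and integer programming when the dimension is small.
\emph{Journal of the ACM}, 1995.

\bibitem{DTCR08}
C.~Demetrescu, M.~Thorup, R.~A. Chowdhury, and V.~Ramachandran.
Oracles for distances avoiding a failed node or link.
\emph{SIAM Journal on Computing}, 2008.

\bibitem{DK26}
D.~Dey and T.~Kavitha.
Low-cost arborescence under edge faults.
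arXiv:2605.13800, 2026.

\bibitem{GW01}
B.~G\"artner and E.~Welzl.
A simple sampling lemma: Analysis and applications in geometric optimization.
\emph{Discrete \& Computational Geometry}, 2001.

\bibitem{GK17}
M.~Gupta and S.~Khan.
Multiple source dual fault tolerant BFS trees.
In \emph{ICALP}, 2017.

\bibitem{KP22}
S.~Kogan and M.~Parter.
Having hope in hops: New spanners, preservers and lower bounds for hopsets.
In \emph{FOCS}, 2022.

\bibitem{Parter15}
M.~Parter.
Dual failure resilient BFS structure.
In \emph{PODC}, 2015.

\bibitem{PP13}
M.~Parter and D.~Peleg.
Sparse fault-tolerant BFS trees.
In \emph{ESA}, 2013.

\bibitem{PP14}
M.~Parter and D.~Peleg.
Fault tolerant approximate BFS structures.
In \emph{SODA}, 2014.

\end{thebibliography}

\end{document}
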